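# On the Bernstein–Sato polynomials of Coxeter arrangements

Claude

*Autonomous unpublished manuscript*

We compute the Bernstein–Sato polynomial, with all its multiplicities, for the product of the positive roots of any finite Coxeter group. For the symmetric group this product is the Vandermonde determinant, and the answer is the formula conjectured by Bapat and Walters [BW].

The approach resembles the shift operator method of [Ch, Section 4]. There the integral of a test function against a deformation of $x^{2k}$ is expressed through integrals with larger $k$. The scalar coefficients of this relation tell where the analytic continuation in $k$ can have poles. We argue in the opposite direction and in arbitrary rank, for the undeformed measure. The Bernstein–Sato polynomial is the smallest coefficient that a shift formula can have, so every pole in the first strip of the continuation forces one of its zeros. The task is to construct test functions with poles of the largest possible order.

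The results are as follows.

1) The multiplicity of a root $-\lambda$ is the largest size of a nested family of subdiagrams of the Coxeter diagram, each satisfying an explicit arithmetic condition (Theorem 1.1). This covers all types, crystallographic or not.

2) In type $A$ this proves the Bapat–Walters conjecture (Corollary 1.2).

3) For $0<\lambda\le 1$ the multiplicity is the order of the pole of one integral of a monomial times the Gaussian over the Weyl chamber. The integrand is positive and the integral converges up to the pole, so nothing can cancel.

4) No such formula exists for general free arrangements. We give two free arrangements in $\mathbf C^4$ with the same intersection lattice and different Bernstein–Sato polynomials (Theorem 1.3). By a theorem of Bath their roots are the same, so only the multiplicities differ.

Section 1 reviews earlier work and states the theorems. Section 2 contains the shift formula and the upper bound for the multiplicities. The Gaussian integrals are estimated in Section 3, and the required monomials are constructed in Section 4. Section 5 completes the proof for Coxeter groups. Section 6 treats the two free arrangements.

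## 1. Main statements

Let $f\in\mathbf C[x_1,\dots,x_n]$ be nonzero and let $D$ be the Weyl algebra. The Bernstein–Sato polynomial $b_f$ is the monic polynomial of least degree such that

$$b_f(s)\,f^s=Q(s)\,f^{s+1}\quad\text{for some } Q\in D[s]. \tag{1.1}$$

It exists by [Be]. We write $m_f(\lambda)$ for the multiplicity of $-\lambda$ as a root of $b_f$.

**Earlier results.** Let $f$ be a product of pairwise non-proportional linear forms that span the dual of $\mathbf C^n$. M. Saito [Sa] proved that the roots of $b_f$ lie in $(-2,0)$ and that $m_f(1)=n$. Walther [Wa] showed, using arrangements that are not free, that the intersection lattice does not determine $b_f$. Davis and Yang [DY] recently proved the strong monodromy conjecture for arrangements, which supplies certain roots. Lőrincz and Yang [LY] study multiplicities of roots through filtrations on $D$-modules.

More is known for free arrangements, which include the Coxeter ones. Narváez Macarro [NM] proved the symmetry

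$$b_f(-s-2)=\pm\, b_f(s). \tag{1.2}$$

Bath [Ba] determined the set of roots. It consists of the numbers $-j/N$ with $r\le j\le 2N-r$, taken over the irreducible flats, where $r$ is the rank of the flat and $N$ is the number of hyperplanes containing it. The multivariable Bernstein–Sato ideals were found by Maisonobe [Ma], and for arbitrary shifts by Guo, Wu and Xiang [GWX]. These results do not determine the multiplicities in $b_f$.

For a Coxeter group $W$, Opdam [O] used shift operators to compute the Bernstein–Sato polynomial of the discriminant on the quotient by $W$. Bapat and Walters [BW] deduced from it a lower bound for the polynomial of the arrangement itself. For the Vandermonde determinant they also gave an upper bound and conjectured the exact formula. The new part of the proof below is the sharp lower bound.

**Coxeter groups.** Let $W$ be a finite Coxeter group of rank $r$ acting on the Euclidean space $\mathbf R^r$, and let $S$ be the set of nodes of its diagram. We regard roots as linear forms and use the simple roots $y_i$ $(i\in S)$ as coordinates. A positive root is a combination of the $y_i$ with nonnegative coefficients, and its support is a connected subset of $S$.

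For $J\subset S$, let $f_J$ be the product of the positive roots supported in $J$, and let $N_J$ be their number. Put $b_J=b_{f_J}$, $b_\emptyset=1$ and $f=f_S$. If $J$ is connected, then $N_J=|J|h_J/2$, where $h_J$ is the Coxeter number (see [Hu]).

A nonempty connected $J$ is called *$\lambda$-active* if

$$\lambda N_J\in\mathbf Z\quad\text{and}\quad |J|\le \lambda N_J\le 2N_J-|J|. \tag{1.3}$$

A family of nonempty connected subsets is *nested* if any two members either are related by inclusion, or are disjoint with no edge between them. These are the nested sets of [DP], in the form used in [CD]. Let $\mu_J(\lambda)$ be the largest cardinality of a nested family of $\lambda$-active subsets of $J$.

**Theorem 1.1.** *a) For every $\lambda\in\mathbf C$, the multiplicity of $-\lambda$ in $b_S$ equals $\mu_S(\lambda)$.*

*b) Equivalently, $b_S$ is the product of the polynomials of the connected components of $S$, and for connected $S$ with $N=N_S$,*

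$$b_S(s)=\operatorname*{lcm}_{J\subsetneq S}\,b_J(s)\ \cdot\prod_{j=r}^{2N-r}\Bigl(s+\frac jN\Bigr). \tag{1.4}$$

*c) Let $0<\lambda\le1$. As $q$ runs over all polynomials, the highest order of a pole at $s=-\lambda$ of the continuation of*

$$\int_{y_i>0} q\,e^{-(x,x)}f^s\,dx$$

*equals $\mu_S(\lambda)$. It is attained by a monomial in the $y_i$.*

Let us check that a) and b) are equivalent. The number $\mu_J$ is additive over the components of $J$. Now let $J$ be connected. The maximal members of a nested family of proper subsets of $J$ are disjoint and not joined by edges, so their union is not $J$. Therefore

$$\mu_J(\lambda)=\chi_J+\max_{I\subsetneq J}\mu_I(\lambda), \tag{1.5}$$

where $\chi_J=1$ if $J$ is $\lambda$-active and $\chi_J=0$ otherwise. This is (1.4) written for multiplicities.

**Corollary 1.2.** *Let $B_n$ be the Bernstein–Sato polynomial of $\prod_{1\le i<j\le n}(x_i-x_j)$, with $B_1=1$. For $n\ge 2$,*

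$$B_n(s)=\operatorname*{lcm}_{\substack{n_1+\dots+n_p=n\\ p\ge2}}\bigl(B_{n_1}\cdots B_{n_p}\bigr)\ \cdot\prod_{j=n-1}^{(n-1)^2}\Bigl(s+\frac{j}{\binom n2}\Bigr).$$

**Examples.** The first case beyond rank two is

$$B_4=(s+\tfrac12)(s+\tfrac23)^2(s+\tfrac56)(s+1)^3(s+\tfrac76)(s+\tfrac43)^2(s+\tfrac32).$$

Invariant test functions do not suffice to see this. The Macdonald–Mehta integral, which is the case $q=1$, has only a simple pole at $-2/3$ and none at $-5/6$.

In type $E_8$ the root $-1/2$ has multiplicity $6$, given by the chain $A_3\subset D_4\subset D_5\subset D_6\subset D_7\subset E_8$. Chains are not always enough. The root $-20/21$ of $B_{15}$ is triple, because $A_{14}$ contains two separated copies of $A_6$, while an active chain has at most two members.

**Free arrangements.** For $c\ne0,1$ put

$$p(x,y)=x\prod_{j=0}^{13}(y-jx),\qquad F_c=p(x,y)\,z(z-x)(z-cx)\,w(z-w). \tag{1.6}$$

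**Theorem 1.3.** *The polynomials $F_c$ define free arrangements of $20$ hyperplanes in $\mathbf C^4$ whose intersection lattice does not depend on $c$. However,*

$$m_{F_2}(1/5)=2,\qquad m_{F_{-1}}(1/5)=1 .$$

## 2. Shift formula

In this section $f$ is any product of $N$ linear forms in $n$ variables. The arguments are standard, and we include them in the form needed later.

**Analytic continuation.** Suppose the forms are real, and let $\mathcal C$ be a connected component of $\{f\ne0\}$ in $\mathbf R^n$. Let $E$ be a smooth function all of whose derivatives decrease rapidly on $\mathcal C$. For $\Re s\ge0$ put

$$I_E(s)=\int_{\mathcal C}E\,|f|^s\,dx .$$

**Proposition 2.1.** *Let $Q^*$ be the formal adjoint of the operator in (1.1). Then*

$$b_f(s)\,I_E(s)=\pm\, I_{Q^*(s)E}(s+1). \tag{2.1}$$

*Hence $I_E$ is meromorphic in $\mathbf C$. The product $b_fI_E$ is holomorphic for $\Re s>-1$ and bounded on the interval $(-1,0]$.*

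For large $\Re s$, the function equal to $|f|^{s+1}$ on $\mathcal C$ and to zero elsewhere has as many continuous derivatives as we wish. So we may integrate (1.1) by parts without boundary terms, which gives (2.1). The right-hand side converges absolutely for $\Re s\ge-1$. Iterating (2.1) continues $I_E$ to the whole plane. $\square$

**Localization.** Fix $\lambda\in\mathbf C$ and put $\varepsilon=s+\lambda$. Let $\Lambda$ be the ring of rational functions of $s$ regular at $-\lambda$, and let $D_\Lambda=D\otimes\Lambda$. Define

$$\Psi_f=\Lambda[x,1/f]\,f^s\big/\,D_\Lambda f^{s+1}.$$

Then $m_f(\lambda)$ is the least $m$ such that $\varepsilon^mf^s=0$ in $\Psi_f$. We say that $u\in\Psi_f$ *vanishes at* a point $v$ if it is killed by a polynomial in $x$ that is nonzero at $v$. Three simple facts will be used.

(i) Write $f=f_vg$, where $f_v$ is the product of the forms vanishing at $v$. If $hf_v^s=0$ in $\Psi_{f_v}$ and $h'\in\mathbf C[x,1/g]$, then $h'hf^s$ vanishes at $v$.

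Indeed, once $g$ is inverted, replacing $f^s$ by $f_v^s$ amounts to the automorphism $\partial_i\mapsto\partial_i+s\,\partial_i(g)/g$ of $D_\Lambda[1/g]$. It identifies the submodules generated by $f^{s+1}$ and by $f_v^{s+1}$.

(ii) Let $f_1,h_1$ and $f_2,h_2$ depend on disjoint sets of variables. If $h_if_i^s=0$ in $\Psi_{f_i}$ for $i=1,2$, then $h_1h_2(f_1f_2)^s=0$ in $\Psi_{f_1f_2}$, since the two operators can be multiplied. In particular $m_{f_1f_2}\le m_{f_1}+m_{f_2}$.

(iii) If $b_f$ has no root in $-\lambda+\mathbf Z$, then $\Psi_f=0$. Indeed, (1.1) then gives $f^{s-j}\in D_\Lambda f^{s-j+1}$ for all $j\ge0$.

**Lemma 2.2.** *Let $h\in\mathbf C[x,1/f]$ be homogeneous of degree $d$. Suppose that $u=\varepsilon^mhf^s\in\Psi_f$ vanishes at every $v\ne0$. Then $\varepsilon u=0$. Moreover, $u=0$ unless $\lambda N-n-d$ is a nonnegative integer.*

By the Nullstellensatz, $u$ is killed by all monomials of some degree $l$. For $\theta=\sum_i\partial_ix_i$ we have

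$$\sum_{|\gamma|=l}\frac{l!}{\gamma!}\,\partial^\gamma x^\gamma=\theta(\theta+1)\cdots(\theta+l-1),\qquad \theta u=(Ns+n+d)u .$$

Therefore $\prod_{j=0}^{l-1}(Ns+n+d+j)\,u=0$. At most one factor vanishes at $s=-\lambda$, and the others are invertible in $\Lambda$. $\square$

**The upper bound.** Apply the lemma with $h=1$ and $m=\max_{v\ne0}m_{f_v}(\lambda)$. By (i) we obtain

$$m_f(\lambda)\le\chi+\max_{v\ne0}m_{f_v}(\lambda), \tag{2.2}$$

where $\chi=1$ if $\lambda N-n\in\mathbf Z_{\ge0}$ and $\chi=0$ otherwise.

Return to Coxeter groups. The roots vanishing at a nonzero complex point form a subsystem conjugate to the one spanned by some $J\subsetneq S$. By induction on the rank, (2.2) and (ii) show that all roots of $b_S$ are negative rational numbers.

For $0<\lambda\le1$ the last inequality in (1.3) holds automatically. So for connected $S$ the number $\chi$ in (2.2) equals $\chi_S$. Comparing with (1.5), the same induction gives

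$$m_{f}(\lambda)\le\mu_S(\lambda)\qquad(0<\lambda\le1). \tag{2.3}$$

## 3. Gaussian integrals

For $a\in\mathbf Z_{\ge1}^S$ put $a(J)=\sum_{i\in J}a_i$ and

$$G_a(s)=\int_{y_i>0}\ \prod_i y_i^{a_i-1}\ e^{-(x,x)}f^s\,dy .$$

We estimate this integral by splitting the chamber into Hepp sectors [He]. The resulting condition for convergence is an instance of the Newton polytope criterion for Mellin transforms (cf. [NP]).

**Proposition 3.1.** *Let $0<\lambda\le1$, and suppose that $a(J)\ge\lambda N_J$ for all $J\subset S$.*

*a) The integral converges for $\Re s>-\lambda$. For real $s\in(-\lambda,0]$, its ratio to*

$$\sum_{J_1\subset\dots\subset J_r}\ \prod_{k=1}^r\frac1{a(J_k)+sN_{J_k}} \tag{3.1}$$

*lies between two positive constants. The sum is over all chains with $|J_k|=k$.*

*b) If $a(J)=\lambda N_J$ for all members of a nested family $\mathcal N$, then $G_a$ has a pole of order at least $|\mathcal N|$ at $-\lambda$, and $m_f(\lambda)\ge|\mathcal N|$.*

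A chain determines an ordering $i_1,\dots,i_r$ of $S$ with $J_k=\{i_1,\dots,i_k\}$. It also determines the sector $0<y_{i_1}<\dots<y_{i_r}$. On this sector substitute

$$y_{i_k}=t_kt_{k+1}\cdots t_r,\qquad 0<t_1,\dots,t_{r-1}<1,\quad t_r>0 .$$

Up to bounded factors, a positive root equals the largest coordinate in its support. This coordinate contains $t_k$ exactly when the support lies in $J_k$. Hence $f$ is comparable to $\prod_k t_k^{N_{J_k}}$. In addition,

$$\prod_i y_i^{a_i}\,\frac{dy_i}{y_i}=\prod_k t_k^{a(J_k)}\,\frac{dt_k}{t_k},$$

and $(x,x)$ is comparable to $t_r^2$. Integrating in each $t_k$ gives the term of (3.1) that corresponds to the chain. This proves a).

For b), list the members of $\mathcal N$ so that each comes after those it contains. Let $U_k$ be the union of the first $k$ members. A member is not covered by the smaller members inside it, so the $U_k$ increase strictly.

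Each $U_k$ is a disjoint union of members with no edges between them, so $a(U_k)=\lambda N_{U_k}$. Complete the $U_k$ to a maximal chain. All terms of (3.1) are positive, and the term of this chain gives

$$G_a(s)\ge \text{const}\cdot(s+\lambda)^{-|\mathcal N|}\qquad\text{as } s\downarrow-\lambda .$$

By Proposition 2.1, $b_fG_a$ stays bounded. Hence $m_f(\lambda)\ge|\mathcal N|$. $\square$

## 4. Locating the poles

It remains to find the exponents $a$. The hypotheses of Proposition 3.1 are easy to satisfy with real exponents. The difficulty is that the exponents must be integers, since the test function has to be smooth along the walls.

Fix $0<\lambda\le1$ and put $\varphi(J)=\lambda N_J$. For $j\in J$, let $h_j(J)$ be the Coxeter number of the component of $J$ containing $j$. Then

$$\varphi(J)=\frac\lambda2\sum_{j\in J}h_j(J). \tag{4.1}$$

Call a connected set $J$ *heavy* if $\lambda h_J\ge2$, and *light* otherwise. Thus $J$ is active exactly when it is heavy and $\varphi(J)$ is an integer. A proper connected subset of a connected set has a strictly smaller Coxeter number.

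**Theorem 4.1.** *Let $S$ be connected, and let $\mathcal N$ be a nested family of active subsets. Then there are a nested family $\mathcal N'$ of active subsets with $|\mathcal N'|=|\mathcal N|$ and a vector $a\in\mathbf Z^S$ such that:*

*a) $a(J)\ge\varphi(J)$ for all $J\subset S$, with equality for $J\in\mathcal N'$;*

*b) $a=(1,\dots,1)$ if $S$ is light, and $a(S)=\lceil\varphi(S)\rceil$ if $S$ is heavy.*

Note that a) gives $a_i\ge\lambda>0$, so $a_i\ge1$.

The proof is by induction on $|S|$. If $S$ is light, it has no active subsets, and $a=(1,\dots,1)$ works by (4.1). So let $S$ be heavy, and put $h=h_S$ and $\mathcal N_0=\mathcal N\setminus\{S\}$.

**The choice of a node.** We select a node $i$ that lies in no member of $\mathcal N_0$. Such nodes exist, as observed before (1.5). If $S$ is not of type $A$, any of them will do.

In type $A$ we need more care. View the nodes as the gaps between $|S|+1$ points in a row. A nested family is then a family of blocks of consecutive points, any two of which are disjoint or related by inclusion. There are two cases.

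(A1) If $\mathcal N_0\ne\emptyset$, move one of its maximal blocks, with everything inside it, to the right end of the row. This gives a nested family of active sets of the same cardinality, and we replace $\mathcal N$ by it. Let $i$ be the gap immediately before the moved block.

(A2) If $\mathcal N_0=\emptyset$, let $i$ be a middle node.

Now apply the induction hypothesis to every component $C$ of $S\setminus\{i\}$, with the members of $\mathcal N_0$ contained in $C$. This defines $a_j$ for $j\ne i$. Define $a_i$ by $a(S)=\lceil\varphi(S)\rceil$. Let $\mathcal N'$ consist of the families obtained in the components, together with $S$ if $S\in\mathcal N$.

Property b) and the equalities in a) hold by construction. So do the inequalities for the sets $J$ not containing $i$. The remaining sets have the form $J=S\setminus K$ with $i\notin K$, and for them it suffices to prove

$$\varphi(S)-\varphi(S\setminus K)-a(K)\ge0. \tag{4.2}$$

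**The rounding errors.** Write $K=K_0\cup K_1$, where $K_0$ lies in the light components of $S\setminus\{i\}$ and $K_1$ lies in the heavy ones. Then $a(K_0)=|K_0|$. For a heavy component $C$ put $\delta_C=a(C)-\varphi(C)$, so that $0\le\delta_C<1$. By the induction hypothesis,

$$a(K\cap C)=a(C)-a(C\setminus K)\le\varphi(C)-\varphi(C\setminus K)+\delta_C .$$

Let $\nu$ be the number of positive roots whose support contains $i$, meets $K_1$ and avoids $K_0$. A root whose support does not contain $i$ is supported in one component. Therefore

$$\varphi(S\setminus K_0)-\varphi(S\setminus K)=\lambda\nu+\sum_{C\text{ heavy}}\bigl(\varphi(C)-\varphi(C\setminus K)\bigr).$$

Put $\Delta=\varphi(S)-\varphi(S\setminus K_0)-|K_0|$. By (4.1) and the inequality $\lambda h\ge2$,

$$\Delta\ge\frac\lambda2\sum_{j\notin K_0}\bigl(h-h_j(S\setminus K_0)\bigr)\ge0. \tag{4.3}$$

Call a heavy component *bad* if it meets $K$ and $\delta_C>0$. Let $k$ be the number of bad components. The preceding formulas show that the left-hand side of (4.2) is at least $\Delta+\lambda\nu-k$. So we must prove

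$$\Delta+\lambda\nu\ge k. \tag{4.4}$$

We may assume $k\ge1$. Then $\lambda<1$, since for $\lambda=1$ all $\delta_C$ vanish. Consequently every heavy component has rank at least two, and $|S|\ge3$.

**Type $A$.** Let $C_1$ and $C_2$ be the parts of $S$ to the left and to the right of $i$. Put $h_1=|C_1|+1$ and $h_2=|C_2|+1$. These are their Coxeter numbers when the parts are nonempty.

Suppose first that $K_0\ne\emptyset$. Then one part is light and the other, say $C$, is bad, so $k=1$. The set $C\cup\{i\}$ avoids $K_0$, and each of its nodes contributes at least $1$ to the sum in (4.3). Thus

$$\Delta\ge\frac\lambda2\,(|C|+1)=\frac{\lambda h_C}2\ge1 .$$

Now suppose that $K_0=\emptyset$. There are $h_2$ roots whose support contains $C_1\cup\{i\}$, and they are counted in $\nu$ if $K$ meets $C_1$. Similarly, $h_1$ roots are counted if $K$ meets $C_2$. The two groups have exactly one root in common.

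In case (A1) the set $C_2$ is active, so $\delta_{C_2}=0$. Hence $k=1$, the bad component is $C_1$, and $\lambda\nu\ge\lambda h_2\ge2$.

In case (A2) we have $|h_1-h_2|\le1$. If there is one bad component $C$, then $\lambda\nu\ge\lambda(h_C-1)\ge2-\lambda\ge1$. If there are two, then $\lambda\nu\ge\lambda(h_1+h_2-1)\ge3$.

This proves (4.4) in type $A$.

**The other types.** We use three numbers attached to $S$.

- $g$ is the least value of $h-h_J$ over the proper connected subsets $J$.
- $M$ is the number of positive roots with support $S$.
- $H$ is the maximum, over all nodes $i$, of $\sum h_C/2$, where the sum is over the components $C$ of $S\setminus\{i\}$ of rank at least two.

The values of $M$ are known [Cp]. They follow from the numbers $N_J$ by inclusion–exclusion over the end nodes of the diagram. The values of $g$ and $H$ are read off from the diagrams.

| $S$ | $B_r\ (r\ge3)$ | $D_r\ (r\ge 4)$ | $E_6$ | $E_7$ | $E_8$ | $F_4$ | $H_3$ | $H_4$ |
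|---|---|---|---|---|---|---|---|---|
| $h$ | $2r$ | $2r-2$ | $12$ | $18$ | $30$ | $12$ | $10$ | $30$ |
| $g$ | $2$ | $2$ | $4$ | $6$ | $12$ | $6$ | $5$ | $20$ |
| $M$ | $r$ | $r-2$ | $7$ | $16$ | $44$ | $10$ | $8$ | $42$ |
| $H$ | $r-1$ | $r-2$ | $4$ | $6$ | $9$ | $3$ | $5/2$ | $5$ |

In every case $M\ge H$. Also $h_C\le g|C|$ for every proper connected $C$. Indeed, $h_C\le2|C|$ in the classical diagrams and $h_C\le4|C|$ in the exceptional ones.

If $K_0\neq\emptyset$, every node of a bad component contributes at least $g$ to the sum in (4.3). So

$$\Delta\ge\frac\lambda2\sum_{C\text{ bad}}g|C|\ge\sum_{C\text{ bad}}\frac{\lambda h_C}2\ge k .$$

If $K_0=\emptyset$, all roots with support $S$ are counted in $\nu$. So

$$\lambda\nu\ge\lambda M\ge\lambda H\ge\sum_{C\text{ bad}}\frac{\lambda h_C}2\ge k .$$

This proves (4.4), and with it Theorem 4.1. $\square$

## 5. Symmetrization

We can now prove Theorem 1.1. Let $0<\lambda\le1$, and choose a nested family of $\mu_S(\lambda)$ active subsets. Apply Theorem 4.1 to each component of $S$. The resulting vector $a$ satisfies the hypotheses of Proposition 3.1, so $m_f(\lambda)\ge\mu_S(\lambda)$. Together with (2.3) this gives

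$$m_f(\lambda)=\mu_S(\lambda)\qquad(0<\lambda\le1). \tag{5.1}$$

Both sides vanish if $\lambda$ is not a positive real number.

Coxeter arrangements are free [OT, Chapter 6], so (1.2) applies to $f$. It says that $m_f(\lambda)=m_f(2-\lambda)$. Condition (1.3) is also invariant under $\lambda\mapsto2-\lambda$. Hence (5.1) holds for all $\lambda$, which proves a) and b). Corollary 1.2 is the case of the diagram $A_{n-1}$.

For c), the monomial just constructed has a pole of order at least $\mu_S(\lambda)$. Conversely, the right-hand side of (2.1) is holomorphic near $s=-\lambda$. This is clear for $\lambda<1$. For $\lambda=1$ it holds because $f^\sigma$ is locally integrable for small negative $\sigma$, by Proposition 3.1 a) with $a=(1,\dots,1)$. So no pole at $-\lambda$ has order greater than $m_f(\lambda)$. $\square$

## 6. Free arrangements

The upper bound (2.2) holds for every arrangement, but it need not be attained. In Section 3 the leading coefficient at the pole could not vanish, by positivity. In the family (1.6) the corresponding integral diverges before the pole is reached, and its leading coefficient depends on $c$. We now prove Theorem 1.3.

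**The lattice.** The factors of $F_c$ form three pencils:

- $\Pi_1$ consists of the fifteen factors of $p$;
- $\Pi_2=\{x,\ z,\ z-x,\ z-cx\}$;
- $\Pi_3=\{z,\ w,\ z-w\}$.

The set of factors vanishing at a point contains none, one or all of the members of each pencil. Every set with this property occurs, as one sees by choosing $x,y,z,w$ in turn. So the intersection lattice is independent of $c$.

The vector fields

$$x\partial_x+y\partial_y+z\partial_z+w\partial_w,\qquad \frac px\,\partial_y,\qquad (z-x)(z-cx)(z\partial_z+w\partial_w),\qquad w(z-w)\partial_w$$

are tangent to all the hyperplanes, and their determinant is $F_c$. By K. Saito's criterion [OT, Theorem 4.19], the arrangement is free.

For $v\ne0$, the polynomial $(F_c)_v$ is a product of irreducible pieces that depend on independent sets of linear forms. The possible pieces are single forms, $\Pi_1$, $\Pi_2$, $\Pi_3$, $\Pi_1\cup\Pi_2$ and $\Pi_2\cup\Pi_3$. Their degrees are $1,15,4,3,18,6$.

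From now on $\lambda=1/5$ and $\varepsilon=s+1/5$. Among these degrees only $15$ is divisible by $5$. So (2.2) and (ii) give multiplicity at most $1$ for every $(F_c)_v$ with $v\neq0$. Thus $\varepsilon F_c^s$ vanishes at all $v\ne0$, and Lemma 2.2 yields

$$\varepsilon^2F_c^s=0,\qquad \varepsilon\,xF_c^s=\varepsilon\,yF_c^s=0\qquad\text{in }\Psi_{F_c}. \tag{6.1}$$

For the last two equalities we used that $\lambda N-n-d=4-4-1<0$.

**A double pole.** Let $c=2$. Take the chamber $0<y<x$, $z>2x$, $0<w<z$, and the test function $E=e^{-z}$. Substitute $y=tx$, $w=uz$ and $x=\tau z$. The integral factors:

$$I_E(s)=\Gamma(20s+4)\int_0^1|p(1,t)|^s\,dt\ \int_0^1u^s(1-u)^s\,du\ \int_0^{1/2}\tau^{15s+1}(1-\tau)^s(1-2\tau)^s\,d\tau .$$

At $s=-1/5$ the first two integrals converge and are positive, and the gamma factor has a simple pole. We have

$$(1-\tau)^s(1-2\tau)^s=1-3s\tau+O(\tau^2).$$

So the last integral equals $-3s/(15s+3)$ plus a function holomorphic at $-1/5$. The pole of $I_E$ is therefore double. By Proposition 2.1 and (6.1), $m_{F_2}(1/5)=2$.

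**The harmonic case.** Let $F=F_{-1}$ and $\rho=x^2/(z^2-x^2)$. We claim that $\rho F^s$ vanishes at every $v\ne0$. There are three cases.

First, suppose that $(x,y)\ne(0,0)$ at $v$. Only pieces of degrees $1,3,4,6$ occur in $F_v$. By (2.2) and (ii), all roots of $b_{F_v}$ lie in $\frac1{12}\mathbf Z$. So $\Psi_{F_v}=0$ by (iii), and (i) applies.

Second, suppose that $x=y=0$ and $z\ne0$ at $v$. Then $F_v$ is $p$, possibly multiplied by one independent linear form, and $\rho$ is $x^2$ times a function regular at $v$. In the two variables $x,y$, the element $x^2p^s\in\Psi_p$ vanishes away from the origin by (i) and (iii). Since $15\lambda-2-2<0$, it is zero by Lemma 2.2. Now apply (ii) and (i).

Third, suppose that $x=y=z=0$ at $v$. Then $F_v=p\,z(z^2-x^2)$ has degree $18$ in the three variables $x,y,z$. By the reasoning of the first two cases, $\rho F_v^s$ vanishes away from the origin of $\mathbf C^3$. Since $18\lambda\notin\mathbf Z$, it is zero by Lemma 2.2. Apply (i) again.

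The claim is proved, and Lemma 2.2 gives

$$\varepsilon\rho F^s=0. \tag{6.2}$$

A direct calculation shows that

$$(\partial_xx+\partial_yy)\,F^s=(15s+2-2s\rho)\,F^s=(15\varepsilon-1-2s\rho)\,F^s .$$

Multiply this identity by $\varepsilon$ and read it in $\Psi_F$. The left-hand side vanishes by (6.1). By (6.1) and (6.2), the right-hand side reduces to $-\varepsilon F^s$. Hence $\varepsilon F^s=0$, that is, $m_F(1/5)\le1$.

Finally, $-1/5=-3/15$ is a root of $b_F$, by Bath's description of the roots applied to the flat $x=y=0$. So $m_F(1/5)=1$, and Theorem 1.3 is proved. $\square$
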